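# Multicut in single-exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $2^{O(k)}n^{O(1)}$-time algorithm for Vertex Multicut in undirected graphs, where $k$ is the size of the cut. For Edge Multicut we obtain the same bound deterministically. The best previous bound for either problem was $k^{O(k)}n^{O(1)}$. Under the Exponential Time Hypothesis, the new exponent is optimal up to a constant factor.

## 1. Introduction

In **Vertex Multicut** we are given an undirected graph $G$, a set of vertex pairs called *demands*, and an integer $k$. Some vertices may be declared undeletable. We seek at most $k$ deletable vertices that meet every path joining a demand pair. **Edge Multicut** deletes edges instead. It is a special case: subdivide every edge and make the original vertices undeletable.

**Previous results.** Marx and Razgon [2], and independently Bousquet, Daligault and Thomassé [3], proved that Multicut is fixed-parameter tractable. The dependence on $k$ has improved as follows.

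| Source | Dependence on $k$ |
|---|---|
| Marx and Razgon [2] | $2^{O(k^3)}$ |
| Chitnis, Cygan, Hajiaghayi and Marx [4], as analysed in [5] | $k^{O(k^2)}$ |
| Chu, Liu, Lokshtanov, Peng, Tian and Xiao [5] (2026) | $k^{O(k)}$ |

Anand, Lee, Long and Saranurak [6] made the dependence on the input size almost linear for Edge Multicut. Single-exponential time was known for a 2-approximation [7], but remained open for the exact problems.

**Theorem 1.** Vertex Multicut has a randomized $2^{O(k)}n^{O(1)}$-time algorithm. It outputs only valid solutions, and finds one with probability at least $2/3$ if one exists.

**Theorem 2.** Edge Multicut has a deterministic $2^{O(k)}n^{O(1)}$-time algorithm.

Edge Multicut on stars is Vertex Cover, so ETH excludes time $2^{o(k)}n^{O(1)}$ for both problems [8]. By the reduction in [9], Theorem 2 also applies to correlation clustering on general graphs with $k$ disagreements.

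**Approach and credit.** We start from an idea of Reidl and Wahlström [1] for Zero Extension. They analyse the labels a vertex can take in optimal solutions of a tree relaxation, and branch to raise the relaxed optimum. For leaf metrics at most two genuine labels are possible, because no vertex lies in three furthest minimum isolating cuts.

We prove a stable version: if the isolating cuts are nearly minimum, then the set of vertices lying in three of them has a small boundary. Consequently, $O(k)$ yes/no questions about an *arbitrary* connected partition with $k$ crossing edges leave two possible labels per vertex (Lemma 4). We apply this recursively to avoid the shadow-removal step of [2, 4, 5].

Compression, the use of Almost 2-SAT, and random sampling of important separators come from [2]; see also [10]. Lemma 3 is a version of the branching in [11]. The bundles of Section 6 are adapted from flow augmentation [12]. For three sets, inequality (1) is known as monogamy of mutual information [13].

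Apart from basic facts about cuts, Theorem 1 uses one external result.

**Almost 2-SAT [14].** Given a multiset of clauses with at most two literals each, one can find an assignment violating at most $k$ of them, if one exists, in deterministic time $2^{O(k)}n^{O(1)}$.

## 2. Preliminaries

Write $\delta(R)$ for the set of edges leaving $R$, and $d(R)=|\delta(R)|$. The function $d$ is submodular. It is also posimodular: $d(A\setminus B)+d(B\setminus A)\le d(A)+d(B)$.

**Guesses.** A *guess* is an independent random choice, uniform among the listed options unless stated otherwise. A positive integer $j$ is guessed with probability $1/(j(j+1))$. Questions are answered by guesses. A branch that receives inconsistent or out-of-range guesses halts.

In the analysis we fix a hidden solution and *prescribe* acceptable outcomes for some guesses, depending on the history. Other guesses may have any outcome. A prescription that holds with conditional probability $q$ has *cost* $\log_2(1/q)$.

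If every run obeying the prescriptions has total cost at most $C$, then they are all obeyed with probability at least $2^{-C}$. To see this, condition each guess on its prescription. This multiplies the probability of any obedient run by at most $2^C$.

**Growing a set.** Let $H$ be a graph and $\mathcal S$ a family of vertex sets. The function
$$f(R)=d(R)+|\{e\in\mathcal S:e\cap R\ne\emptyset\}|$$
is submodular. For disjoint $F^+,F^-$, the procedure $\mathrm{Grow}(F^+,F^-,\mathcal S)$ repeats the following.

1. Compute the unique largest minimizer $R$ of $f$ subject to $F^+\subseteq R$ and $R\cap F^-=\emptyset$.
2. If some $v\notin R\cup F^-$ has a neighbour in $R$, ask whether $v$ belongs to the hidden set, and add it to $F^+$ or $F^-$ accordingly. Otherwise return $R$.

**Lemma 3.** Grow runs in polynomial time and asks at most $2f(R)$ questions, where $R$ is its output. Suppose the answers are truthful for a set $A$ that contains $F^+$, avoids $F^-$, and has a vertex of $F^+$ in each component of $H[A]$. Then $A\subseteq R$ and $f(R)\le f(A)$.

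*Proof.* A positive answer raises the minimum and, by submodularity, enlarges $R$. A negative answer leaves $R$ unchanged and gives a new edge from $R$ to $F^-$, which stays in $\delta(R)$. So each kind of answer occurs at most $f(R)$ times. At the end all neighbours of $R$ lie in $F^-$, so no path in $A$ starting in $F^+$ leaves $R$. Finally, $A$ is feasible for the last minimization. ∎

## 3. Two labels per vertex

A *labelling* $\varphi$ gives each vertex a label or the value $0$. Let $\mathrm{cr}(\varphi)$ count the edges whose ends have different values. Call $\varphi$ *anchored at $T$* if it is nonzero on $T$ and, for each label $i$, every component induced by $\varphi^{-1}(i)$ meets $T$.

**Lemma 4.** Suppose $\varphi$ is anchored at $T$ and known on $T$. A polynomial-time procedure, asking questions "is $\varphi(v)=i$?", finds lists $\Lambda(v)$ of at most two labels such that $\varphi(v)\in\Lambda(v)$ whenever $\varphi(v)\ne0$. It asks at most $40\,\mathrm{cr}(\psi)$ questions, for **every** labelling $\psi$ that agrees with $\varphi$ on $T$ and on the questioned vertices.

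*Proof.* If $T=\emptyset$, return empty lists. Otherwise start with $F_i^+=T\cap\varphi^{-1}(i)$ and $F_i^-=\emptyset$. A *round* does the following.

1. Add $\bigcup_{j\ne i}F_j^+$ to each $F_i^-$. Let $\mu$ be the sum over $i$ of the minimum cut values between $F_i^+$ and $F_i^-$.
2. For each $i$, run $\mathrm{Grow}(F_i^+,F_i^-,\emptyset)$ to obtain $R_i\supseteq\varphi^{-1}(i)$, keeping the enlarged sets $F_i^\pm$. Put $\nu=\sum_i d(R_i)$.

Repeat until a round has $\nu\le 3\mu/2$. Each round's $\mu$ is at least the preceding round's $\nu$. From now on $\mu,\nu,R_i$ refer to the last round. The earlier values of $\nu$ grow geometrically and sum to at most $3\mu$. By Lemma 3, all rounds together ask at most $9\mu$ questions.

Let $P_i$ consist of the vertices in $R_i$ and in no other $R_j$. Let $Z$ consist of the vertices in at least three of the sets. Then
$$\sum_i d(P_i)+d(Z)\le\sum_i d(R_i).\tag{1}$$
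Indeed, consider an edge whose ends belong to the sets $R_i$ indexed by $I$ and by $J$. It contributes $|I\triangle J|$ on the right. On the left it contributes $0$ if $I=J$, and at most $2$ otherwise. It contributes $2$ only if $I,J$ are distinct singletons, or one is a singleton and the other has size at least three. In both cases $|I\triangle J|\ge2$.

Each $P_i$ is feasible for the constraints at the start of the last round. Hence $T\cap Z=\emptyset$ and $d(Z)\le\nu-\mu\le\mu/2$.

For $u\notin Z$ set $\Lambda(u)=\{i:u\in R_i\}$. For each edge $uv$ with $u\notin Z$ and $v\in Z$, and each $i\in\Lambda(u)$, ask whether $\varphi(v)=i$. This takes at most $\mu$ questions. The restriction of $\varphi$ to $Z$ is anchored at the vertices with positive answers. Recurse on $Z$.

The sets $\psi^{-1}(i)\setminus Z$ are also feasible at the start of the last round. If $m$ edges with both ends outside $Z$ have differently valued ends under $\psi$, then $\mu\le2m+d(Z)$, so $\mu\le4m$. This level therefore asks at most $10\mu\le40m$ questions, and those $m$ edges do not occur at later levels. ∎

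**Lemma 5.** Suppose a graph has a hidden partition into connected classes with at most $\kappa$ edges between classes, and $W$ is a given set of at most $\kappa$ vertices. The induced partition of $W$ can be found in polynomial time with $9\kappa$ yes/no questions.

*Proof.* Take an unclassified $w\in W$, with class $A$. Run Grow from $\{w\}$, with $F^-=\emptyset$ and $\mathcal S$ the singletons of $W$. Then ask which vertices of $R\cap W$ belong to $A$. This takes at most $3(d(A)+|A\cap W|)$ questions. Sum over the classes. ∎

## 4. Reduction to a separation theorem

Consider a graph $\Gamma$ of maximum degree three, a set $W$ meeting each of its components, and an indexed family $\mathcal H$ of nonempty vertex sets. Fix a hidden partition of $V(\Gamma)$ into connected *classes*.

A class is *lit* if it meets $W$, and *dark* otherwise. An edge or vertex set is *mixed* if it meets at least two classes. A member of $\mathcal H$ is a *double* if it meets at least two lit classes.

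**Theorem 6.** Suppose $|W|$, the number of mixed edges, and the number of mixed members of $\mathcal H$ sum to at most a given $\kappa$. In time $2^{O(\kappa)}n^{O(1)}$ and with cost $O(\kappa)$, one can produce:

1. the partition of $W$ induced by the lit classes $A_1,\dots,A_r$;
2. lists of size at most two, with $i\in\Lambda(v)$ for all $v\in A_i$;
3. a family $\mathcal D\subseteq\mathcal H$ that contains every member lying inside a dark class and contains no double.

We first derive Theorem 1 from this.

### 4.1 Compression and 2-SAT

Add the demands one at a time. The previous solution, together with one end of the new demand, gives a set $W$ of at most $k+1$ vertices meeting every demand path. Let $X$ be a solution. Guess and delete $X\cap W$, adjusting $k$ and the demands. Discard components that avoid $W$. We may now assume $X\cap W=\emptyset$ and $W\neq\emptyset$.

Call the components $A_1,\dots,A_r$ of $G-X$ that meet $W$ *lit*. A vertex of $X$ is *shared* if it has neighbours in two lit components. A *guide* for $X$ consists of the sets $W\cap A_i$, a vertex set $U$, and lists $\Lambda(v)$ of size at most two for $v\in U$, such that:

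- every shared vertex lies in $U$;
- every $v\in U\setminus X$ lies in some $A_i$ with $i\in\Lambda(v)$.

**Lemma 7.** Given a guide for $X$, a solution can be found deterministically in time $2^{O(k)}n^{O(1)}$.

*Proof.* Pad empty lists with an arbitrary label. Use variables $a_{v,i}$, meaning $v\in A_i$, and $y_{v,i}$, meaning that $v$ has a neighbour in $A_i$. The following clauses are mandatory, that is, repeated $k+1$ times:

- $a_{w,i}$ for $w\in W\cap A_i$;
- $a_{u,i}\to y_{v,i}$ for adjacent $u,v$;
- $\neg y_{v,i}\lor\neg a_{v,j}$ for $i\ne j$;
- $\neg a_{s,i}\lor\neg a_{t,i}$ for each demand $(s,t)$.

A vertex $v\in U$ *owns* the clause $\bigvee_{i\in\Lambda(v)}a_{v,i}$. A vertex $v\notin U$ owns the clauses $y_{v,i}\to a_{v,i}$ for all $i$. Clauses owned by undeletable vertices are mandatory.

The intended assignment violates only clauses owned by $X$, and at most one for each vertex. Conversely, take an assignment violating at most $k$ clauses, and let $X'$ be their owners. If $a_{u,i}$ holds and $v\notin X'$ is adjacent to $u$, then $a_{v,i}$ holds. A demand path avoiding $X'$ contains a vertex of $W$, so both its ends would receive the same label. This is forbidden. Thus $X'$ is a solution, and Almost 2-SAT finds such an assignment. ∎

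### 4.2 A skeleton in which the solution has low degree

**Lemma 8.** A guide for $X$ can be produced in time $2^{O(k)}n^{O(1)}$ with cost $O(k)$.

*Proof.* Add a root $\rho$ adjacent to $W$ and take a depth-first search tree. Let $Z_v$ be the set of descendants of $v$, including $v$. Its outside neighbours $N(Z_v)$ are proper ancestors of $v$.

Colour $W\cup\{\rho\}$ blue, and guess red or blue for every other vertex. Prescribe that $X$ is red and that, for each $x\in X$, the highest vertex of $N(Z_x)\setminus X$ is blue, if it exists.

Call $v\ne\rho$ *blocked* if $N(Z_v)$ has no blue vertex. A vertex of $G$ is *visible* if neither it nor any ancestor is blocked. All of $W$ is visible.

Let $v$ be blocked. For $x\in X\cap Z_v$, the set $Z_x$ has no neighbour outside $Z_v\cup X$, since the highest such neighbour would be blue. So any edge from $Z_v$ to $N(Z_v)\setminus X$ starts at a vertex whose tree path to $v$ avoids $X$. Consequently:

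- $N(Z_v)\setminus X$ lies in a single component of $G-X$.
- No $x\in X\cap Z_v$ is shared. Any lit component adjacent to $x$ meets $Z_v$ and $W$, and therefore meets $N(Z_v)\setminus X$.

Form $G'$ from the graph induced on the visible vertices by making $N(Z_v)$ a clique for each highest blocked $v$. Two visible vertices outside $X$ are connected in $G'-X$ exactly when they are connected in $G-X$. Each shared vertex is visible. It has $G'$-neighbours in two lit components: follow a path through each component towards $W$ until the first visible vertex.

For visible $v$, let $\mathrm{low}(v)$ be the highest blue vertex of $N(Z_v)$. If $v$ is adjacent to $\mathrm{low}(v)$, let $v$ point to it. Otherwise let $v$ point to a child $u$ with $\mathrm{low}(v)\in N(Z_u)$. This child is visible and has the same low vertex.

Following pointers from $v$ reaches its proper ancestor $\mathrm{low}(v)$, so the pointers form a tree $\Theta$ rooted at $\rho$. A red vertex receives a pointer only from its DFS parent. Hence vertices of $X$ have degree at most two in $\Theta$, and $\Theta-\rho-X$ has at most $|W|+|X|$ components.

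Next guess a set of *green* visible vertices. Let $\Gamma$ consist of $\Theta-\rho$ and all edges of $G'$ with two green ends. Prescribe that no vertex of $X$ is green and that the following $O(k)$ vertices are green:

- the ends of at most $|W|+|X|$ edges that join the components of $\Theta-\rho-X$ into those of $G'-X$;
- for each shared vertex, two $G'$-neighbours in different lit components.

For visible $v$, let $e_v$ consist of $v$ and its green $G'$-neighbours. These sets form $\mathcal H$. Take as classes the components of $G'-X$ and the visible vertices of $X$ as singletons.

The classes are connected in $\Gamma$, at most $2k$ edges are mixed, and $e_v$ is mixed only if $v\in X$. Every component of $\Gamma$ meets $W$. To obtain maximum degree three, replace each vertex by a path in the same class and distribute its edges along the path. One vertex of the path represents it in $W$ and $\mathcal H$.

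Apply Theorem 6 with $\kappa=4k+1$ and put $U=\{v\text{ visible}:e_v\notin\mathcal D\}$. If $v$ is shared, then $e_v$ is a double, so $v\in U$. If $v\in U\setminus X$, then $e_v$ lies in the class of $v$, which must be lit. This is a guide. ∎

Repeating each compression step $2^{O(k)}\log n$ times and verifying the outputs proves Theorem 1. It remains to prove Theorem 6.

## 5. Proof of Theorem 6

Find the partition of $W$ by Lemma 5. The rest of the algorithm is recursive.

A *call* receives a region $Q$, a nonempty set $T\subseteq Q$ of labelled terminals, and a family $\mathcal H_Q\subseteq\mathcal H$ of subsets of $Q$. The set $T$ contains $W\cap Q$ and every vertex of $Q$ with a neighbour outside $Q$. The root call receives $(V(\Gamma),W,\mathcal H)$. Within a call, cuts are taken in $\Gamma[Q]$. For sets avoiding $T$, they equal the cuts in $\Gamma$.

Steps 1 and 2 of a call add members of $\mathcal H_Q$ to $\mathcal D$ and mark vertices *hard* or *soft*. Marks are local to the call, and $T$ is hard from the start. Step 3 makes recursive calls.

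In the analysis, some calls are *true*, including the root. Only these have prescriptions. We maintain two invariants.

- The region of any other call lies inside one class. Such a call cannot add a double to $\mathcal D$.
- In a true call, a terminal has label $i$ if it lies in $A_i$, and label $\bot$ if its class is dark. Some dark classes contained in $Q$ are *open*, and $\mathcal H_Q$ contains all members of $\mathcal H$ inside them.

At the root all dark classes are open. We *close* a class only when all members inside it have entered $\mathcal D$. A class that stays open is passed to a true child.

### Step 1: classes that meet a terminal

Define $\varphi$ on $Q$ to be $i$ on $A_i$, $\bot$ on dark classes meeting $T$, and $0$ elsewhere. It is anchored at $T$, because the classes are connected. Apply Lemma 4, prescribing truthful answers. At the root, this supplies the lists required by Theorem 6.

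Let $\mathcal B$ consist of the members of $\mathcal H_Q$ all of whose vertices have $\bot$ in their lists. Let $\mathcal S\subseteq\mathcal B$ consist of those whose lists together contain at least two lit labels. Every double in $\mathcal B$ belongs to $\mathcal S$. A member of $\mathcal S$ meeting $A_i$ is mixed, since otherwise all its lists would be $\{\bot,i\}$.

For each lit label $i$ on $T$ in turn:

1. Run $\mathrm{Grow}(T\cap A_i,\emptyset,\mathcal S)$ for the hidden set $A_i\cap Q$.
2. For each member of $\mathcal S$ meeting the output, ask whether it meets $A_i$. If so, remove it from $\mathcal S$, $\mathcal B$ and $\mathcal H_Q$.

Prescribe truthful answers. No double remains in $\mathcal B$. Add $\mathcal B$ to $\mathcal D$ and close all open classes meeting $T$.

For every questioned vertex $v$, guess whether to mark it hard. Prescribe that it is marked exactly when $\varphi(v)\ne0$.

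### Step 2: marking

Section 6 describes this polynomial-time step. For now we need the following guarantee.

> **(A)** No double is added to $\mathcal D$. A class $K$ that remains open has no hard vertex and at most $d(K)+2$ soft vertices.

### Step 3: choosing the children

For $L\subseteq Q$ without hard vertices, define its *value*
$$c(L)=d(L)+|\{v\in L:v\text{ is soft}\}|.$$
Nonempty sets have positive value. A *flat* is a nonempty connected set without hard vertices such that every proper superset without hard vertices has greater value.

Run Grow from a vertex of a flat $L$, excluding hard vertices, with $\mathcal S$ the soft singletons and answers truthful for $L$. By Lemma 3 it returns $L$. Thus each vertex lies in at most $4^j$ flats of value at most $j$, and these can be enumerated in time $4^jn^{O(1)}$.

The algorithm selects each flat of value at most $4\kappa$ independently with probability $8^{-c(L)}$. It keeps the inclusion-maximal selected flats and groups them into *clusters*, the components of their intersection graph. Each cluster gives a child:

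- Its region $Q'$ is the union of its flats.
- Its terminals $T'$ are the soft vertices in $Q'$ and, for each of its flats $L$, the ends in $L$ of the edges of $\delta(L)$.
- The label of $v\in T'$ is guessed from $\Lambda(v)\cup\{\bot\}$.
- It receives the members of $\mathcal H_Q$ contained in $Q'$.

Children are disjoint and avoid $T$. So there are at most $|V(\Gamma)|$ calls, and the running time is as claimed.

**Prescriptions.** The *closure* of an open class $K$ is the largest minimizer of $c$ among its supersets without hard vertices. It is connected, since an extra component would have positive value. It is therefore a flat. By (A), its value is at most
$$2d(K)+2\le4d(K)\le4\kappa.\tag{2}$$
By submodularity, every flat containing $K$ contains its closure.

Call the inclusion-maximal closures *true flats*. For each, fix an *owner*: an open class whose closure it is. A mixed edge of $\Gamma[Q]$ is *settled* if neither end lies in a true flat. Let $p$ be the number of settled edges, and $s$ the total value of the true flats.

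Prescribe that all true flats are selected. Also prescribe that no other selected flat contains an end of a settled edge, or the inner end of an edge leaving a true flat. The selection probabilities of flats containing a given vertex sum to at most $\sum_{j\ge1}4^j8^{-j}=1$, and each is at most $1/8$. So this costs $O(p+s)$.

Every other selected flat is now either inside a true flat, or disjoint from all true flats and unmixed. Hence a cluster either consists of true flats or lies inside one class. Declare the former children true, and prescribe correct labels on their terminals, of which there are at most $s$ in total.

The invariants hold. Since the recursion is finite, every dark class is eventually closed. Thus $\mathcal D$ is correct.

### Bounding the cost

Let $h$ count the mixed members initially in $\mathcal H_Q$ that are not passed to a true child. Summing over true calls,
$$\sum p\le\kappa,\qquad\sum h\le\kappa,\qquad\sum|T|\le\kappa+\sum s.\tag{3}$$

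Obtain $\psi$ from $\varphi$ by assigning $0$ throughout the true flats chosen in Step 3. Then $\mathrm{cr}(\psi)\le p+s$. Because of the hard marks, $\psi$ agrees with $\varphi$ on $T$ and on all vertices questioned in Step 1.

Lemma 4 therefore costs $O(p+s)$. In the Grow run for label $i$, the set $\psi^{-1}(i)$ stays feasible. So $f(R)$ is at most $d(\psi^{-1}(i))$ plus the number of members removed for that label. Thus Step 1 costs $O(p+s+h)$.

To bound $\sum s$, we link the true flats into chains. Suppose $L$ belongs to the cluster defining a true call, and its owner $K$ is still open at Step 3 of that call. Choose a true flat of that step containing $K$, and call it the *successor* of $L$.

For that call's $Q$ and $T$,
$$K\subseteq N\subseteq Q\setminus T\quad\Longrightarrow\quad d(N)\ge c(L),\tag{4}$$
where $c(L)$ is the value in the parent call. Indeed, $N$ had no hard or soft vertices there, and $L$ was the closure of $K$. In particular, values do not decrease along successors.

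Distinct flats $L_1,L_2$ of one cluster cannot have successors in the same cluster. Such a cluster would be connected, avoid $T$, and contain both owners. It would therefore lie inside $L_1$. Then $L_1$ would contain the owner of $L_2$, hence $L_2$, contradicting maximality.

So the true flats form disjoint chains, and each cluster contains at most one flat that is not first in its chain. If this flat exists and its owner is open after Step 1, we call it the *target* of the cluster's call.

Let $\Delta$ be the sum of $d(K)$ over the classes that are open after Step 1 and are closed or receive a soft vertex in Step 2. An open class with a soft vertex is closed in Step 1 of the child. So each class contributes at most once, and $\sum\Delta\le2\kappa$. Section 6 also proves:

> **(B)** Step 2 costs $O(|T|+p+s+h)$.
>
> **(C)** If the target has value $b$ and has a successor, then $b\le12(p+s-b+\Delta)$.

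The owner of a chain's last flat is closed in that flat's call, so different chains have different last owners. By (2), the last values sum to at most $8\kappa$. The same bound follows for the first values, for the second values, and for the total increase along all chains.

Every flat that is neither first nor last is a target with a successor. If their values are $b$ and $b'$, write $s-b=(s-b')+(b'-b)$. The other true flats chosen in that call are first or second in their chains. Summing (C), the values of these targets total at most
$$12(\kappa+16\kappa+8\kappa+2\kappa).$$
Hence $\sum s=O(\kappa)$. By (3) and (B), the total cost is $O(\kappa)$. This proves Theorem 6, given (A)–(C).

## 6. Implementing Step 2

The algorithm guesses whether to skip this step, use Section 6.1, or use Section 6.2. If there is no target, prescribe skipping.

Otherwise let $K$ be the target's owner and $b$ its value. By (4) and Menger's theorem, there are $b$ edge-disjoint paths from $K$ to $T$ in $\Gamma[Q]$. Fix them for the analysis. Note that $1\le b\le3|T|$.

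In both cases the algorithm guesses a set $I$ of labels occurring on $T$, at cost at most $|T|$. Put $Y=\varphi^{-1}(I)$, and let $b_I$ count the fixed paths ending in $Y$. Let $Y^*$ be $Y$ minus the true flats chosen in Step 3. Then $d(Y^*)\le p+s$.

When proving (C), let $L'$ be the target's successor, $b'$ its value, and $g=p+s-b\ge0$. We claim
$$d(Y^*)\le b_I+2g.\tag{5}$$
The set $E_0=\delta(Y^*)\setminus\delta(L')$ has size at most $p+s-b'$. Consider a fixed path ending outside $Y$, and its last edge in $\delta(L')$. Either this edge is not in $\delta(Y^*)$, or the path later uses an edge of $E_0$. Thus
$$|\delta(L')\setminus\delta(Y^*)|\ge b-b_I-|E_0|.$$
It follows that $d(Y^*)\le b_I+(b'-b)+2|E_0|$, proving (5).

For (C), it suffices to show that $g\ge b/12$ or $\Delta\ge b/12$.

### 6.1 One label receives more than $2b/3$ paths

Prescribe that $I$ consists of all the other labels. Run $\mathrm{Grow}(T\cap Y,T\setminus Y,\emptyset)$ with answers truthful for $Y$, marking questioned vertices as in Step 1. Its output satisfies $Y\subseteq R$ and $d(R)\le d(Y^*)$.

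Add to $\mathcal D$ all members of $\mathcal H_Q$ disjoint from $R$. Each meets at most one lit class. Then guess at most one end of an edge of $\delta(R)$ to mark soft.

- If $K\cap R=\emptyset$, prescribe no mark and close $K$. The target has no successor.
- If $R$ splits $K$, prescribe a mark in $K$. Then $\Delta\ge d(K)\ge b$.
- If $K\subseteq R$, prescribe no mark. By (5), $2b/3<d(R)\le b/3+2g$, so $g>b/6$.

The cost is $O(|T|+p+s)$, and (A)–(C) hold.

### 6.2 No label receives more than $2b/3$ paths

Prescribe $I$ with $b/3\le b_I\le2b/3$. Either one label suffices, or labels can be added until the total first reaches $b/3$. Let $Y'$ consist of the vertices with nonzero labels outside $I$.

We search for $K$ using states $(P,B,P')$ that partition $Q$, starting from $(T\cap Y,\ Q\setminus T,\ T\setminus Y)$. A *cut* is a set $C$ with $P\subseteq C\subseteq P\cup B$. Let $\lambda$ be the minimum of $d(C)$, and call its minimizers *tight*.

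Let $C\subseteq C'$, where $C$ is tight or equals $P$, and $C'$ is tight or equals $P\cup B$. *Narrowing to $C'\setminus C$* means passing to the state $(C,\ C'\setminus C,\ Q\setminus C')$. This does not increase $d(B)$. Indeed, for tight $C$, posimodularity gives
$$d(B\setminus C)\le d(B)+d(C)-d(P)\le d(B),$$
and the other side is symmetric.

The prescribed branch always has $K\cap B\ne\emptyset$. In each state the algorithm guesses whether to Stop. Otherwise it makes the first applicable move of the other four. A branch with $B=\emptyset$ halts.

**Stop.** For each vertex of $B$ incident with $\delta(B)$, guess hard, soft or neither, and halt. Among these vertices, prescribe a hard mark for each one outside the open classes, one soft mark in each open class represented, and no other marks.

Prescribe stopping exactly when one of the following holds:

1. $K\not\subseteq B$;
2. $\lambda>5b/6$;
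3. fewer than $b/6$ edges of $\delta(B)$ have their inner end in $Y$, or the same holds for $Y'$.

**Component.** If $\Gamma[B]$ is disconnected, guess a component to be the new $B$. Assign the other components' vertices to $P$ or $P'$ according to one tight cut. Prescribe the component containing $K$.

**Pin.** If no tight cut lies strictly between $P$ and $P\cup B$, guess two edges of $\delta(B)$, with inner ends $z,z'$. Move $z$ to $P$ and $z'$ to $P'$, and mark both hard. Prescribe $z\in Y$ and $z'\in Y'$. This strictly increases $\lambda$, and increases $d(B)$ by at most two.

**Trim.** If $P$ or $P\cup B$ is not tight, the smallest and largest tight cuts divide $B$ into three parts. Guess one and narrow to it. Prescribe a part meeting $K$.

**Cylinder.** Now $B$ is connected and both $P$ and $P\cup B$ are tight. So $B$ has the same number $w\le\lambda$ of edges to $P$ as to $P'$. Take a maximal chain of tight cuts
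$$P=C_0\subset C_1\subset\dots\subset C_m=P\cup B.$$
For $i<j$, the value $d(C_j\setminus C_i)$ is $2\lambda$ minus twice the number of edges between $C_i$ and $Q\setminus C_j$. It is therefore at most $d(B)$, with equality exactly when all those edges join $P$ to $P'$.

Call $C_j\setminus C_i$ a *bundle* if it is connected and equality holds. Starting at $C_0$, repeatedly take the shortest possible bundle. This gives bundles $N_1,\dots,N_t$ and a possibly empty remainder $N_{t+1}$ that is not a bundle. Apart from $P$–$P'$ edges, every edge lies in one term or joins consecutive terms of
$$P,\ N_1,\ \dots,\ N_t,\ N_{t+1}\cup P'.\tag{6}$$
Divide each chosen bundle $C_j\setminus C_i$ into its *body* $C_{j-1}\setminus C_i$ and its *last block* $C_j\setminus C_{j-1}$. The body is not a bundle. Now guess one of two options.

*Fork*, prescribed when no $N_i$ with $i\le t$ lies inside an open class.

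- Each bundle independently guesses one action: mark one of its vertices soft, start a branch narrowed to its body, or start a branch narrowed to its last block.
- The remainder guesses whether to start a branch narrowed to it.
- Prescribe a branch in one part meeting $K$. Prescribe the soft mark for every other mixed bundle, and no branch in the remainder unless it is the chosen part.
- Unmixed bundles receive no prescriptions.

*Finish*, prescribed otherwise.

- Guess the positive integers $a$ and $t+1-a'$. Prescribe that $N_a$ and $N_{a'}$ are the first and last unmixed bundles.
- Mark one vertex soft in each bundle $N_i$ with $i\le a$ or $i\ge a'$.
- Guess whether to apply Lemma 9 below to $M=N_a\cup\dots\cup N_{a'}$ and mark all of $M$ hard. Prescribe this exactly when neither $N_a$ nor $N_{a'}$ lies in an open class. In that case (6) shows that every open class meeting $M$ is contained in $M$, and we close these classes.
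- Halt.

New branches have disjoint proper subsets of $B$ as their middle sets. So the search takes polynomial time for all guesses.

### 6.3 A dark bundle between two unmixed bundles

**Lemma 9.** Suppose $N_a,N_{a'}$ are unmixed and some $N_\beta$, with $a<\beta<a'$, lies in a dark class. Let $\mathcal H_M$ consist of the members of $\mathcal H_Q$ inside $M$. Let $q$ count the mixed edges of $\Gamma[M]$ and the mixed members of $\mathcal H_M$. In polynomial time and with cost $O(1+q)$, we can add to $\mathcal D$ a subfamily of $\mathcal H_M$ containing every member inside a dark class and no double.

*Proof.* Guess whether $\mathcal H_M$ contains a double, prescribing the truth. If it does not, add all of it.

Suppose it does. Since $M\cap W=\emptyset$, (6) shows that every lit class meeting $M$ contains $N_a$ or $N_{a'}$. So these bundles lie in distinct lit classes $A$ and $A'$. The set $A\cap M$ is connected and lies before $N_\beta$. Likewise $A'\cap M$ is connected and lies after it. Every dark class meeting $M$ lies inside $M$ and meets an interval of bundles. At most $q$ bundles of $M$ are mixed.

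The *span* of a member of $\mathcal H_M$ is the smallest interval of bundle indices covering it. The *depth* of an interval is the number of distinct spans containing it.

Let $J^*=[\ell,r]$ be the intersection of the spans of the doubles. Then $\ell<\beta<r$. Moreover, $A$ meets every bundle from $a$ to $\ell$, and $A'$ meets every bundle from $r$ to $a'$. An unmixed member whose span contains $J^*$ lies in a dark class, so both ends of its span are mixed bundles. Hence the depth $D$ of $J^*$ is at most $q+q^2$.

Guess $D$, at cost $O(1+q)$. Compute the inclusion-maximal intervals of depth at least $D$. They include $J^*$, because enlarging it loses the span of a double.

For each such interval $J$, guess whether to activate it. If it is active, let $\mathcal S_J$ consist of the members whose spans contain $J$. Run $\mathrm{Grow}(N_a,\emptyset,\mathcal S_J)$ in $\Gamma[M]$, and guess which members of $\mathcal S_J$ meeting the output to *spare*. Finally add all unspared members of $\mathcal H_M$ to $\mathcal D$.

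Prescribe that $J^*$ is active, that its answers are truthful for $A\cap M$, and that it spares exactly the members of $\mathcal S_{J^*}$ meeting $A$. These include every double. They are all mixed, because they extend past $\beta$. So $f(A\cap M)\le q$, and the cost is $O(1+q)$.

Prescribe that any other $J$ is inactive if $\mathcal S_J$ has a member inside a dark class. Such a $J$ is not contained in $J^*$, so its left end is before $\ell$ or its right end is after $r$. The bundle at that end meets both the dark class and $A$ or $A'$, so it is mixed. Maximal intervals have distinct left ends and distinct right ends. Thus there are at most $2q$ such prescriptions. No member inside a dark class is spared. ∎

### 6.4 Verification for Section 6.2

**Proof of (A).** An unprescribed branch stays inside an unmixed bundle that is not in an open class. It marks no vertex of an open class and adds no double. Prescribed hard marks avoid the classes that remain open, and Lemma 9 adds no double.

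The mixed bundles given soft marks by the prescribed branch are pairwise disjoint. If such a mark lies in a class $K'$, its bundle contains an edge of $\delta(K')$. The final move gives each class at most two further soft marks. This proves (A).

**Proof of (B).** Initially $d(B)\le3|T|$. Since $\lambda$ never decreases, the prescribed branch makes at most $b+1$ Pins. Only Pins increase $d(B)$. So both $d(B)$ and its total decrease are $O(|T|)$.

A Component move with $j$ options costs $\log_2j$ and decreases $d(B)$ by at least $j-1$. A Trim is never immediately followed by a Trim. A Fork either decreases $d(B)$ or is followed by Stop, Component or Pin. Therefore the prescribed branch has $O(|T|)$ moves.

Because stopping condition 3 fails at a Pin, each Pin costs at most $2\log_2(6d(B)/b)=O(|T|/b)$. Thus all Pins together cost $O(|T|)$, as does a Stop.

Fork and Finish additionally cost $O(1)$ for each marked mixed bundle. Each such bundle contains a settled edge, contains an edge leaving a true flat, or lies inside a true flat together with its soft vertex. Since these bundles are disjoint, there are at most $p+s$ of them.

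Finally, if Lemma 9 is applied, all of $M$ becomes hard, so $q\le p+h$. This proves (B).

**Proof of (C).** Suppose first that the prescribed branch ends with Finish. Then an open class $K'$ containing a bundle is closed or receives a soft vertex. If $K'=K$, then $\Delta\ge b$. Otherwise $K\subseteq B$ lies on one side of that bundle. By (6), at most $w\le5b/6$ of the fixed paths can leave that side without entering the bundle. Hence $\Delta\ge d(K')\ge b/6$.

Otherwise the branch ends with Stop. Under condition 1, $K$ receives a soft vertex, so $\Delta\ge b$.

For condition 2, observe that throughout the prescribed branch
$$d\bigl(P\cup(Y^*\cap B)\bigr)\le d(Y^*).$$
Initially equality holds. Narrowing takes a union or intersection with a tight cut, which cannot increase the value. A Component move replaces the contributions of the other components by optimal ones. A Pin does not change the set, since $z\in Y^*$ and $z'\notin Y^*$. With (5),
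$$5b/6<\lambda\le d(Y^*)\le2b/3+2g,$$
so $g>b/12$.

For condition 3, we may assume $K\subseteq B$ and, by symmetry, that the condition holds for $Y$. At least $b/3$ fixed paths end in $Y$. More than $b/6$ of them first leave $B$ from a vertex $z\notin Y$.

If $z$ lies in an open class for at least $b/12$ of these paths, then $\Delta\ge b/12$. Each such class receives a soft vertex, and the path must leave the class.

Otherwise $z$ is hard for more than $b/12$ of the paths. After $z$, each such path uses an edge of $\delta(Y^*)$. At most $p+s-b'$ paths use an edge of $E_0$. Each remaining one crosses $\delta(L')$ both before and after $z$, because $K\subseteq L'$ and $z\notin L'$. All $b$ fixed paths cross $\delta(L')$, so at most $b'-b$ cross it more than once. Hence $g>b/12$.

This proves (C), and completes the proofs of Theorems 6 and 1. ∎

## 7. A deterministic algorithm for Edge Multicut

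As before, compression gives a set $W$ of at most $k+1$ vertices meeting every demand path: take one end of each edge of the previous solution and one end of the new demand. Discard components avoiding $W$.

Choose a solution $S$ of size at most $k$ that minimizes the number of vertices reachable from $W$ in $G-S$, and then minimizes $|S|$. Take the components of $G-S$ as classes. No edge of $S$ has two dark ends, so $\sum_{K\text{ dark}}d(K)\le k$.

Define flats with $W$ hard and no soft vertices. Every dark class $K$ is a flat. Otherwise there is a connected $L\supsetneq K$ avoiding $W$ with $d(L)\le d(K)$, and $L$ contains a lit vertex. After replacing $S$ by $(S\setminus\delta(K))\cup\delta(L)$, every path from $W$ avoids both $L$ and $S$. This gives a solution with fewer reachable vertices, a contradiction.

Call a flat *bad* if it contains an edge joining two lit classes. There are at most $k4^j$ bad flats of value $j$. We enumerate selections among the $N\le4^kn$ flats of value at most $k$, one of which includes every dark class and no bad flat.

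Hash the flats of value $j$ into $k8^j$ buckets, using the same seed for all $j$. The Carter–Wegman family [15] has $N^{O(1)}$ seeds and collision probability at most the reciprocal of the number of buckets. For some seed, at most $k$ bad flats share a bucket with a dark class, since this bounds their expected number.

Give each bucket the value of its flats. Enumerate all seeds and all sets of buckets of total value at most $k$. The number of these sets is at most
$$16^k\prod_{j\ge1}(1+16^{-j})^{k8^j}\le(16e)^k.$$
One choice covers all dark classes and at most $k$ bad flats.

Intersect each choice with every member of an $(N,2k)$-universal family. Such a family realizes every subset of any set of at most $2k$ elements, and can be constructed in time $2^{O(k)}N^{O(1)}$ [16]. This yields the desired selection.

Now enumerate the $O(k)$ answers in Lemmas 5 and 4 to obtain the partition of $W$ and the lists. Subdivide every edge. Let $U$ consist of the subdivision vertices of edges not inside any selected flat, each receiving the list of one end. For the correct choices, this is a guide for $S$. Lemma 7 finds a solution, which we verify. This proves Theorem 2. ∎
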